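\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\Fv}{\mathfrak{v}}
\newcommand{\ot}{\otimes}
\newcommand{\sh}{^{\sharp}}
\newcommand{\cf}{{\it cf.\/}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

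\begin{document}
\title{\bf Sums of two nilpotent Lie rings and\\ Kegel's problem in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a Lie algebra of any dimension, over a field of characteristic other than $2$, is solvable whenever it is the sum of two nilpotent subalgebras. Its derived length is bounded in terms of the two nilpotency classes alone. The proof first attaches a grading to each summand, by adjoining a commutative algebra of multiplication operators, and then compares the two gradings. As an application we settle Kegel's 1963 problem for Lie rings: a bounded term of the derived series is annihilated by a bounded power of $2$. In characteristic $2$, where solvability is known to fail, we show that such a sum still satisfies a polynomial identity.
\end{abstract}

\section*{Introduction}

A product of two abelian groups is metabelian, by a theorem of It\^o~\cite{Ito} whose proof also works for Lie rings. A finite product of two nilpotent groups is solvable, by the theorem of Wielandt and Kegel (\cf~\cite{AFG}). In 1963 Kegel~\cite{Kegel} asked whether a Lie ring which is the sum of two nilpotent subrings must be solvable. For finite-dimensional algebras the answer is affirmative in characteristic $0$ (Goto~\cite{Goto}). In prime characteristic the question was taken up by Kostrikin~\cite{Kos}. The finite-dimensional case was settled for $p>5$ by Zusmanovich~\cite{Zus1}, using Weisfeiler's work on solvable maximal subalgebras and a dimension count, and for $p>2$ by Panyukov~\cite{Pan}. For $p=2$ there is a counterexample, due to Petravchuk~\cite{Pet}.

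In odd characteristic and arbitrary dimension, the strongest earlier result we know of, also due to Petravchuk, covers the sum of an abelian subalgebra and one of class $2$ (\cf~\cite[\S 7]{Burde}). The finite-dimensional theorems give no bound for the derived length, a question discussed by Burde~\cite{Burde}. For finite groups it has recently been shown that no such bound exists~\cite{Exact}.

The present paper removes the restrictions on the dimension and on the classes, and shows that $2$ is the only exceptional prime.

\begin{theorem}\label{A}
Over a field of characteristic different from $2$, every Lie algebra which is the sum of two nilpotent subalgebras is solvable.
\end{theorem}

Let us describe the method. A decomposition $L=A+B$ is the infinitesimal form of a Kac decomposition of a group, except that $A\cap B$ need not vanish. Our approach resembles the treatment of such decompositions by Moscovici and Rangipour~\cite{MR}. There the projection onto one factor gives rise to a commutative algebra of multiplication operators, and the computations are then split into homogeneous parts by a grading element lying in one factor. In our situation no grading element is given, and the multiplication operators serve to create one.

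Let $q$ be the class of $B$, and let $\pi:L\to A$ be a linear map with $x-\pi x\in B$. The multilinear map
\[
z(x_1,\dots,x_q)=[x_1-\pi x_1,\dots,x_q-\pi x_q]
\]
is annihilated by $B$, and is a sum of $2^q$ terms, each of them nearly equivariant under $A$. A suitable ideal of $A$, acting on the arguments, produces commuting operators on a subquotient of the $L$-module generated by $z$. Over the algebra of these operators, the same ideal has only finitely many weights. In this way a minimal counterexample is replaced by a graded one, with $A$ in degree zero. Enlarging the scalars by operators on multilinear expressions is a familiar device in the theory of identities (\cf~\cite{Raz}).

Applying the construction to both summands gives diagonalizable derivations $t$ and $h$, which annihilate $A$ and $B$ respectively. Let $h_\lambda$ be the components of $h$ with respect to $t$, and let $I$ be the ideal generated by $h$. We show that, up to scalars, for each $\lambda\neq0$ the subalgebra $A$ contains an `Euler element' $a$, satisfying
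\[
[a,h_\mu]=\delta_{\lambda\mu}\,h_\mu,\qquad \mu\neq0 .
\]
Since $A$ is nilpotent, $a$ has the single eigenvalue $\delta_{\lambda\mu}$ on the whole eigenspace $I_\mu$. The eigenvalues of a derivation add under brackets, and when $2\neq0$ this forces the spaces $I_\mu$, $\mu\neq0$, to generate a nilpotent subalgebra. No structure theory of modular Lie algebras is needed.

Theorem~\ref{A} leads to a uniform answer to Kegel's question in its original form.

\begin{theorem}\label{B}
For every $c$ there are integers $d(c)$ and $e(c)$ such that every Lie ring $L$ which is the sum of two nilpotent subrings of class at most $c$ satisfies
\[
2^{e(c)}\,L^{(d(c))}=0 .
\]
In particular, if $L$ has no $2$-torsion, its derived length is at most $d(c)$.
\end{theorem}

We do not obtain explicit values for these bounds. The construction of the gradings is valid in every characteristic, and yields a second application.

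\begin{theorem}\label{C}
Over any field, a Lie algebra which is the sum of two nilpotent subalgebras satisfies a nontrivial polynomial identity.
\end{theorem}

In particular such an algebra has no non-abelian free subalgebra, which answers a question of Zusmanovich~\cite[Question 4]{Zus2}. Apart from the Poincar\'e--Birkhoff--Witt theorem, the only outside result we use is a theorem of Bahturin and Zaicev~\cite{BZ}, and it is needed only for Theorem~\ref{C} in characteristic $2$.

\tableofcontents

\section{Construction of gradings via multiplication operators}

In this section we show that a minimal counterexample to Theorem~\ref{A} or Theorem~\ref{C} can be replaced by a graded one. We begin by specifying the induction, then produce the weights over an extended ring of scalars, and finally separate them. The ground field $k$ is arbitrary.

\subsection{Critical decompositions}

By a \emph{decomposition} we mean a Lie $k$-algebra written as a sum $L=A+B$, not necessarily direct, of two nilpotent subalgebras. Every quotient of $L$ inherits a decomposition. So does every subalgebra $L'$ containing one of the summands; for instance $L'=A+(B\cap L')$ if $A\subset L'$.

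We write $\gamma_j(A)$ for the lower central series, with $\gamma_1(A)=A$, and $\cl(A)$ for the nilpotency class. If $V$ is a space of operators on $X$, then $V^mX$ is the span of the elements $v_1\cdots v_mx$. We say that $V$ \emph{acts nilpotently} if $V^mX=0$ for some $m$.

The first lemma is the linear form of a classical remark on factorized groups.

\begin{lemma}\label{centre}
Let $X$ be an $L$-module and $Z\subset X$ a subspace annihilated by $B$. Then $K=U(A)Z$ is an $L$-submodule, and $LK=AK$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $LU(L)=AU(A)+U(L)B$.
\end{proof}

\begin{lemma}\label{nil}
If $B$ acts nilpotently on $L/B$, then $L$ is solvable.
\end{lemma}

\begin{proof}
Let $r=\cl(A)$ and suppose $B^mL\subset B$. We use induction on $r+m$. If $r=0$ or $m=0$, then $L=B$. Otherwise let $I$ be the ideal generated by $\gamma_r(A)$. By induction $L/I$ is solvable. Lemma~\ref{centre}, with the summands exchanged, gives $[L,I]=[B,I]$. The subalgebra $L'=B+[L,I]$ therefore satisfies $B^{m-1}L'\subset B$, and is solvable by induction. It contains $[I,I]$, so $L$ is solvable.
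\end{proof}

To treat the two theorems together, we fix one of two families $\mathcal F$ of multilinear Lie polynomials: either the polynomials defining solvability of length $1,2,\dots$, or all the nonzero ones. A Lie algebra is called \emph{small} if it satisfies an identity $f=0$ with $f\in\mathcal F$. Solvable algebras are small. Smallness passes to subalgebras and quotients, and also to extensions, by substituting one polynomial into another in disjoint sets of variables.

We call an $L$-module $X$ small if the image of $L$ in $\End X$ is small. A module with a finite filtration whose factors are small is itself small, because the ideal annihilating all the factors acts nilpotently.

Let $j(A)$ be the least $j\geq1$ such that $\gamma_j(A)$ acts nilpotently on $L$, and define $j(B)$ likewise. The \emph{complexity} of the decomposition is
\[
\cl(A)+\cl(B)+j(A)+j(B).
\]
None of the four terms increases on passing to a quotient, or to a subalgebra containing a summand.

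\begin{definition}
A decomposition is \emph{critical} if $L$ is not small, while all decompositions of lower complexity over $k$ are small.
\end{definition}

By Lemma~\ref{nil}, a critical decomposition has $j(A)\geq2$ and $j(B)\geq2$.

\subsection{The algebra of weights}

For the rest of this section $L=A+B$ is critical, and we put
\[
r=\cl(A),\qquad q=\cl(B),\qquad N=\gamma_{j(A)-1}(A).
\]
Thus $[N,A]$ acts nilpotently on $L$.

Given a commutative $k$-algebra $C$, a \emph{weight} is a $k$-linear map $\chi:N\to C$ vanishing on $[N,A]$. A module over $C\ot U(A)$ is \emph{triangular}, with weights in a set $\Phi$, if it has a finite filtration by submodules such that on each factor $N$ acts through some $\chi\in\Phi$. This property passes to subquotients.

Let $C_1$ be the symmetric algebra on the direct sum of $q$ copies of $N/[N,A]$, and let $\alpha_1,\dots,\alpha_q:N\to C_1$ be the tautological weights. For $\ell\in k^q$ and $S\subset\{1,\dots,q\}$ put
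\[
\chi_\ell=\sum_i\ell_i\alpha_i,\qquad \chi_S=\sum_{i\in S}\alpha_i .
\]

\begin{lemma}\label{module}
There is a $C_1\ot U(L)$-module $M_1$ which is triangular with weights among the $\chi_S$, and which is not small as an $L$-module.
\end{lemma}

\begin{proof}
Let $H=\Hom_k(L^{\ot q},L)$. The algebra $L$ acts on $H$ through the values. Commuting with it, $A^{\oplus q}$ acts through the arguments, an element $a$ of the $i$th copy sending $\phi$ to $-\phi(\dots,[a,x_i],\dots)$. In particular $H$ is a module over $\Fa=A\oplus A^{\oplus q}$.

Choose a complement to $B$ inside $A$, let $\pi:L\to A$ be the projection onto it along $B$, and define $z\in H$ as the left-normed commutator
\[
z(x_1,\dots,x_q)=[x_1-\pi x_1,\dots,x_q-\pi x_q].
\]
Its values span $\gamma_q(B)$, which is central in $B$. Hence $B$ annihilates $U(A^{\oplus q})z$. By Lemma~\ref{centre}, the space $M=U(\Fa)z$ is stable under $L$.

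The values of the elements of $M$ span the ideal $I$ generated by $\gamma_q(B)$. The quotient $L/I$ has lower complexity and so is small. The annihilator $K$ of $M$ in $L$ centralizes $I$. Thus $K\cap I$ is abelian and $K$ is small. Since $L$ is not small, neither is $M$.

Now expand $z=\sum_S\pm z_S$, where $z_S$ is the commutator with entries $x_i$ for $i\in S$ and $\pi x_i$ for $i\notin S$. For $n\in N$, let $d_S(n)\in\Fa$ have the entry $n$ in the copy of $A$ acting on the values and in the copies indexed by $S$, and $0$ elsewhere. By the Leibniz rule, $d_S(n)z_S$ is the sum, over $i\notin S$, of the commutators obtained by replacing $\pi x_i$ with $[n,\pi x_i]$. Iterating, and using the nilpotency of $A$, we find
\begin{equation}\label{near}
d_S(N)^{qr}z_S=0 .
\end{equation}

The ideal $\Fn=[N,A]^{\oplus(q+1)}$ of $\Fa$ acts nilpotently on $H$, and $\Fv_S=d_S(N)+\Fn$ is also an ideal of $\Fa$. In a product of elements of $d_S(N)$ and of $\Fn$, move the latter to the left. Their number does not change, and each of them absorbs fewer than $r$ of the other factors into commutators. By \eqref{near}, some power of $\Fv_S$ therefore annihilates $z_S$. As $\Fv_S$ is an ideal, the same power annihilates $U(\Fa)z_S$. It follows that $M\subset\sum_SU(\Fa)z_S$ has a finite filtration by $\Fa$-submodules, each factor being annihilated by some $\Fv_S$.

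Finally, filter $M$ by the powers of $[N,A]^{\oplus q}$ acting on the arguments. This is a finite filtration by submodules over $L\oplus A^{\oplus q}$, so one of its factors $M_1$ is not small. On $M_1$ the operators $\phi\mapsto\phi(\dots,[n,x_i],\dots)$, $n\in N$, commute with each other and vanish for $n\in[N,A]$. We let $\alpha_i(n)$ act by them. On a subquotient of $M_1$ annihilated by $\Fv_S$, the action of $N$ on the values is then given by $\chi_S$.
\end{proof}

\begin{proposition}\label{form}
There are a commutative $k$-algebra $C$, an ideal $J\subset C$, a quotient $E$ of the Lie $C$-algebra $C\ot L$, and a finite set of weights $\Phi$ containing $0$, such that:
\begin{enumerate}
\item $E$ is triangular, with weights in $\Phi$;
\item for distinct $\chi,\psi\in\Phi+\Phi$, the ideal generated by $(\chi-\psi)(N)$ contains $J$;
\item none of the Lie algebras $J^mE$ is small.
\end{enumerate}
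\end{proposition}

\begin{proof}
Choose a subspace $\Lambda\subset k^q$ which is maximal with the following property: some $C_1\ot U(L)$-subquotient $M_2$ of $M_1$ is not small and is annihilated by $\chi_\ell(N)$ for all $\ell\in\Lambda$. Let $C$ be the quotient of $C_1$ by the ideal these subspaces generate, and let $E$ be the image of $C\ot L$ in $\End_C(M_2)$.

Let $\Phi$ be the set of differences $\chi_S-\chi_{S'}$, viewed as maps into $C$. Filtering the source and the target shows that $\End_C(M_2)$ is triangular with weights in $\Phi$. This gives (1). To obtain (2), define $J$ as the product of the ideals generated by $(\chi-\psi)(N)$, over all pairs of distinct $\chi,\psi\in\Phi+\Phi$.

Each such $\chi-\psi$ is induced by some $\chi_\ell$ with $\ell\notin\Lambda$. So for every $s$, the module $M_2/J^sM_2$ has a finite filtration in which each factor is annihilated by $\chi_\ell(N)$ for some $\ell\notin\Lambda$. By the maximality of $\Lambda$ it is small. Hence $J^sM_2$ is not small. If $f\in\mathcal F$ had degree $n$ and vanished on $J^mE$, the values of $f$ on $L$ would annihilate $J^{mn}M_2$. This proves (3).
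\end{proof}

For a weight $\chi$, let $E(\chi,e)$ be the set of elements of $E$ annihilated by all products of $e$ operators $\ad n-\chi(n)$, $n\in N$. By the Leibniz rule,
\begin{equation}\label{add}
[E(\chi,e),E(\psi,e')]\subset E(\chi+\psi,e+e').
\end{equation}
The usual decomposition into generalized weight spaces holds up to powers of $J$.

\begin{lemma}\label{crt}
\begin{enumerate}
\item There are $e$ and $s$ such that, for all $m\geq0$,
\[
J^{m+s}E\subset\sum_{\chi\in\Phi}\big(J^mE\cap E(\chi,e)\big).
\]
\item For every $e'$ there is an $s'$ with the following property. If $x_\chi\in E(\chi,e')$ for $\chi\in\Phi+\Phi$ and $\sum x_\chi=0$, then $J^{s'}x_\chi=0$ for all $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $C\ot U(A)$ the subspace $V_\chi=\{n-\chi(n):n\in N\}$ contains $[N,A]$, and is thus normalized by $A$. The one-sided ideal $\Fp_\chi$ which it generates is therefore two-sided, and $E(\chi,e)$ is the annihilator of $\Fp_\chi^e$ in $E$. When an element of $V_\psi$ is moved to the left across elements of $V_\chi$, it stays in $V_\psi$ and absorbs fewer than $r$ of them. Hence
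\begin{equation}\label{move}
\Fp_\chi^{e+r}\,\Fp_\psi\subset\Fp_\psi\,\Fp_\chi^e .
\end{equation}
Moreover, for distinct $\chi,\psi\in\Phi+\Phi$ we have $J\subset\Fp_\chi+\Fp_\psi$, so that
\begin{equation}\label{comax}
J^{2e}\subset\Fp_\chi^e+\Fp_\psi^e .
\end{equation}

Being triangular, $E$ is annihilated by a product $\Fp_{\psi_1}\cdots\Fp_{\psi_u}$ with $\psi_i\in\Phi$. Put $e=ur$ and $\Fq_\chi=\Fp_\chi^e$. By \eqref{move} we can extract $\Fp_{\psi_1},\dots,\Fp_{\psi_u}$ successively on the left from the product of all the $\Fq_\chi$, $\chi\in\Phi$, taken in any order. Every such product thus annihilates $E$.

Let $\Fr_\chi$ be the product of the $\Fq_\psi$ with $\psi\in\Phi\setminus\{\chi\}$, in some order. Then $\Fr_\chi E\subset E(\chi,e)$. By \eqref{comax}, each ideal $\Fq_\chi+\Fr_\chi$ contains a power of $J$. Multiplying these ideals together gives $J^s\subset\prod_\chi\Fq_\chi+\sum_\chi\Fr_\chi$ for some $s$. Applying this to $J^mE$ proves (1).

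In (2), the element $x_\chi=-\sum_{\psi\neq\chi}x_\psi$ is annihilated by both $\Fp_\chi^{e'}$ and $\prod_{\psi\neq\chi}\Fp_\psi^{e'}$. By \eqref{comax}, the sum of these two ideals contains a power of $J$.
\end{proof}

\subsection{Separation of the weights}

The elements of $J$ may all act nilpotently on $E$, so we cannot separate the weights by inverting one of them. We pass instead to sequences which lie in higher and higher powers of $J$.

Let $R$ be a commutative $k$-algebra with an ideal $\Fm$. An $R$-module will be called \emph{torsion-free} if $\Fm x=0$ implies $x=0$.

We take $R=C^{\Nb}$. For a subspace $V$ of $C$ or of $E$, let $V^\infty$ be the space of sequences $(x_i)$ such that $x_i\in J^{m_i}V$ for some integers $m_i\to\infty$, where $J^0=C$. Put $\Fm=C^\infty$ and
\[
L\sh=E^\infty/T,\qquad
T=\{(x_i)\in E^\infty:\ \text{for some $s$, }J^sx_i=0\text{ for all large }i\}.
\]
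This is a Lie $R$-algebra. Let $A\sh$ and $B\sh$ be the subalgebras obtained in the same way from the images of $A$ and $B$ in $E$. The algebra $L$ acts termwise on $L\sh$ by $R$-linear derivations $\rho(x)$. For $\zeta=(\zeta_i)\in\Fm$, the derivation $\zeta\rho(x)$ is the inner derivation defined by $(\zeta_ix)$. Thus
\begin{equation}\label{inner}
\Fm\,\rho(L)\subset\ad L\sh .
\end{equation}

\begin{theorem}\label{graded}
The algebra $L\sh$ is torsion-free, and $L\sh=A\sh+B\sh$ is a critical decomposition. There is a grading by $R$-submodules
\[
L\sh=\bigoplus_{\chi\in\Phi}L\sh_\chi
\]
such that $L\sh_0$ contains $A\sh$ and is small.
\end{theorem}

\begin{proof}
Let $(x_i)\notin T$. Choose $i_1<i_2<\cdots$ with $J^{2s}x_{i_s}\neq0$, and then $\zeta_{i_s}\in J^s$ with $J^s\zeta_{i_s}x_{i_s}\neq0$. Setting the remaining $\zeta_i$ equal to zero gives $\zeta\in\Fm$ with $(\zeta_ix_i)\notin T$. So $L\sh$ is torsion-free.

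Let $f\in\mathcal F$. Since $f$ does not vanish on $J^{2i}E$, it has a value on $J^iE$ which is not annihilated by $J^i$. As $i$ varies, the arguments define elements of $L\sh$ on which $f$ does not vanish. So $L\sh$ is not small.

Clearly $L\sh=A\sh+B\sh$. The elements of $\gamma_j(A\sh)$ are represented by sequences in $C\gamma_j(A)$, and similarly for $B\sh$. Hence none of the four terms of the complexity has increased, and the decomposition is critical.

For $\chi\in\Phi+\Phi$, let $L\sh_\chi$ consist of the classes having a representative with all its terms in a single $E(\chi,e')$. By Lemma~\ref{crt}(2) the sum of these submodules is direct. By Lemma~\ref{crt}(1) every class is a sum, over $\chi\in\Phi$, of classes represented in $E(\chi,e)$, with the fixed exponent $e$ of that lemma. Consequently $L\sh_\chi=0$ for $\chi\notin\Phi$, and every element of $L\sh_\chi$ is represented in $E(\chi,e)$. By \eqref{add} we have obtained a grading.

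Since $N$ acts nilpotently on $A$, we have $A\sh\subset L\sh_0$. As $L\sh_0$ is represented in $E(0,e)$, the ideal $\gamma_{j(A)-1}(A\sh)$ acts nilpotently on it. So the decomposition $L\sh_0=A\sh+(B\sh\cap L\sh_0)$ has lower complexity, and is small.
\end{proof}

\section{Pairs of toral elements}

We now compare two gradings, one attached to each summand. The comparison is made first when both components of degree zero are nilpotent, and the general case is then reduced to that one. In this section $k$ has characteristic different from $2$, and $R$ is any commutative $k$-algebra with an ideal $\Fm$. On a first reading one may take $R=\Fm=k$, in which case all the closures below are trivial.

\sub�section{Euler elements}

For a submodule $K$ of an $R$-module $X$, define its \emph{closure} by
\[
\overline K=\{x\in X:\ \text{for every sequence }\zeta_1,\zeta_2,\ldots\in\Fm,\ \
\zeta_1\cdots\zeta_nx\in K\text{ for some }n\}.
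\]
This is the saturation for a standard torsion theory. If $\Fm x\subset\overline K$, then $x\in\overline K$. In a torsion-free module, every $x\neq0$ admits a sequence with all $\zeta_1\cdots\zeta_nx\neq0$, so that $\overline 0=0$. Thus $K$ is closed exactly when $X/K$ is torsion-free, and $\overline K$ is always closed. An $R$-linear map $f$ sends $\overline K$ into $\overline{f(K)}$. In a Lie $R$-algebra it follows that $[\overline K,\overline{K'}]\subset\overline{[K,K']}$.

\begin{definition}\label{toral}
A \emph{toral datum} $(G,A,B,t,h)$ consists of a torsion-free Lie $R$-algebra $G$, nilpotent $R$-subalgebras $A$ and $B$ with
\[
\Fm G\subset A+B,
\]
an element $t$ of the center of $A$, and an element $h$ of the center of $B$. We require $\ad t$ and $\ad h$ to be diagonalizable on $G$, with finitely many eigenvalues, all in $k$.
\end{definition}

The centralizers of $t$ and $h$ are denoted $G^t$ and $G^h$. A subscript $\lambda\in k$ always refers to the eigenspaces of $\ad t$. Thus $G^t=G_0$ and $h=\sum_\lambda h_\lambda$.

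\begin{lemma}\label{centre2}
Let $Z\subset G$ be an $R$-submodule commuting with $B$, and let $K=U(A)Z$. Then $[G,K]\subset\overline{[A,K]}$. In particular $\overline K$ is an ideal of $G$.
\end{lemma}

\begin{proof}
We show that $[G,y]\subset\overline{[A,K]}$ for $y=[a_1,[\dots,[a_n,v]\dots]]$, with $a_i\in A$ and $v\in Z$, by induction on $n$. Since $\Fm G\subset A+B$, it suffices to consider $[b,y]$ with $b\in B$. For $n=0$ this vanishes. For $y=[a_1,y']$ it equals $[[b,a_1],y']+[a_1,[b,y']]$, and the induction hypothesis applies to both terms.
\end{proof}

We put $I=\overline{U(A)Rh}$. By the lemma, this is an ideal containing $h$.

\begin{lemma}\label{euler}
Assume that
\begin{equation}\label{tangent}
h_\lambda\in[h,G]+G^t\qquad\text{for all }\lambda\neq0 .
\end{equation}
Then $[t,I]$ generates a nilpotent subalgebra, of class at most $2$. If moreover $G^t=A$, then $[t,I]$ is abelian.
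\end{lemma}

\begin{proof}
Fix $\lambda\neq0$ and write $h_\lambda=[x,h]+g$ with $g\in G^t$. For each $\zeta\in\Fm$ choose $a_\zeta\in A$ with $\zeta x-a_\zeta\in B$. Then $[a_\zeta,h]=\zeta h_\lambda-\zeta g$. Since $a_\zeta$ commutes with $t$, taking components gives
\begin{equation}\label{eul}
[a_\zeta,h_\mu]=\delta_{\lambda\mu}\,\zeta h_\mu,\qquad\mu\neq0 .
\end{equation}

For $\epsilon\in k$, let $Y(\epsilon)$ be the submodule of those $y\in G$ which are annihilated by all sufficiently long products of operators $\ad a_\zeta-\epsilon\zeta$, $\zeta\in\Fm$. The Leibniz rule gives
\[
[Y(\epsilon),Y(\epsilon')]\subset Y(\epsilon+\epsilon'),
\]
and $A\subset Y(0)$ because $A$ is nilpotent. In particular each $Y(\epsilon)$ is stable under $A$.

For $\epsilon\neq\epsilon'$ we have $Y(\epsilon)\cap Y(\epsilon')=0$. Indeed, if this intersection were nonzero, it would contain some $y\neq0$ annihilated by all the $\ad a_\zeta-\epsilon\zeta$. On $Ry$ the operator $\ad a_\zeta-\epsilon'\zeta$ is multiplication by $(\epsilon-\epsilon')\zeta$. A power of $\Fm$ would then annihilate $y$, which is impossible.

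The closures $\overline Y(\epsilon)$ obey the same bracket rule. They too intersect trivially in pairs, since the intersection of two closures is the closure of the intersection. As $A$ preserves the eigenspaces of $t$, we have $I_\mu\subset\overline{U(A)Rh_\mu}$. Hence, by \eqref{eul},
\begin{equation}\label{Imu}
I_\mu\subset\overline Y(\delta_{\lambda\mu}),\qquad\mu\neq0 .
\end{equation}

Let $\mu\neq0$ and $\lambda+\mu\neq0$. Then $[I_\lambda,I_\mu]$ lies in $\overline Y(1+\delta_{\lambda\mu})$, and also in $I_{\lambda+\mu}\subset\overline Y(0)$. As $1$ and $2$ are nonzero in $k$, this bracket vanishes.

In the remaining case $\mu=-\lambda$ we have $\mu\neq\lambda$, so $[I_\lambda,I_{-\lambda}]\subset G^t\cap\overline Y(1)$. For $\nu\neq0$, the bracket of this space with $I_\nu$ lies both in $\overline Y(1+\delta_{\lambda\nu})$ and in $I_\nu\subset\overline Y(\delta_{\lambda\nu})$, and therefore vanishes. Since $\lambda$ was arbitrary, the first assertion follows. If $G^t=A$, then $G^t\subset Y(0)$, and $[I_\lambda,I_{-\lambda}]=0$ as well.
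\end{proof}

\subsection{The case of nilpotent centralizers}

\begin{proposition}\label{cartan}
In a toral datum with $G^t=A$ and $G^h=B$, one has $[t,G]=[h,G]$.
\end{proposition}

\begin{proof}
Call such a datum \emph{balanced} if the conclusion holds. We first check that \eqref{tangent} implies that it is balanced.

Note that if an ideal has nilpotent quotient, then it contains $[t,G]$ and $[h,G]$, because on that quotient $t$ and $h$ act both nilpotently and diagonalizably. Now $I\supset[h,G]$ and $G=B\oplus[h,G]$. So $G/I$ is nilpotent, whence $[t,G]=[t,I]$. By Lemma~\ref{euler} this space is abelian. As $G=A\oplus[t,G]$, it is an ideal with nilpotent quotient, and so contains $[h,G]$. Then $[h,G]$ is abelian too, and by the same reasoning it contains $[t,G]$.

The quotient of $G$ by a closed ideal again satisfies the hypotheses of the proposition, since by diagonalizability centralizers map onto centralizers. We claim:
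\begin{quote}
if $K$ is a closed ideal and $G/K$ is balanced, then $G$ is balanced.
\end{quote}
The proposition is the case $K=G$.

The assumption gives $h_\lambda\in[t,G]\subset[h,G]+K$ for $\lambda\neq0$. If $K$ is central, then $K\subset G^t$. If $K\cap B=0$, then $K\subset[h,G]$. In both cases \eqref{tangent} holds, and the claim follows. By symmetry it also holds when $K\cap A=0$.

In general, let $u(K)$ and $v(K)$ be the least integers $u,v\geq0$ such that
\[
A^{u}(K\cap A)=0,\qquad B^{v}(K\cap B)=0 .
\]
We argue by induction on $u(K)+v(K)$, and may assume that both terms are positive. Let $Z$ be the intersection of $K$ with the center of $B$. Put
\[
K_1=\overline{U(A)Z},\qquad K_2=\overline{[G,K_1]} .
\]
By Lemma~\ref{centre2} these are closed ideals, with $K_2\subset K_1\subset K$ and $K_2\subset\overline{[A,K]}$.

Since $B^{v(K)-1}(K\cap B)\subset Z$, the ideal $K/K_1$ of $G/K_1$ has smaller $v$ and no larger $u$. So $G/K_1$ is balanced. As $K_1/K_2$ is central in $G/K_2$, the latter is balanced too.

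Finally, the projection onto $G^t=A$ is $R$-linear and commutes with $A$. Applying it to $K_2\subset\overline{[A,K]}$ gives
\[
K_2\cap A\subset\overline{[A,K\cap A]} .
\]
Thus $u(K_2)<u(K)$, while $v(K_2)\leq v(K)$. By induction, $G$ is balanced.
\end{proof}

\subsection{The general case}

The centralizers $G^t$ and $G^h$ need not be nilpotent. They become so in a subquotient which still contains $t$ and $h$.

\begin{theorem}\label{pair}
In every toral datum, $[t,I]$ generates a nilpotent subalgebra of class at most $2$.
\end{theorem}

\begin{proof}
Let $D=G^t\cap G^h$, and let $P$ be the normalizer of $D$ in $G$. Both are closed subalgebras, and $P$ contains $t$ and $h$. The quotient $G'=P/D$ is torsion-free. In it, the centralizers of the images of $t$ and $h$ are
\[
A'=(P\cap G^t)/D,\qquad B'=(P\cap G^h)/D .
\]

Let $x\in P$ and $\zeta\in\Fm$, and write $\zeta x=a+b$ with $a\in A$ and $b\in B$. Then $[a,D]\subset G^t$, and also
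\[
[a,D]\subset[\zeta x,D]+[b,D]\subset G^h .
\]
Hence $a$ belongs to $P$, and so does $b$. This shows that $\Fm G'\subset A'+B'$.

If in addition $x\in G^t$, then $b=\zeta x-a\in D$. So $\Fm A'$ lies in the image of the nilpotent algebra $A\cap P$. Some term of the lower central series of $A'$ is therefore annihilated by a power of $\Fm$, and vanishes because $G'$ is torsion-free. Thus $A'$ is nilpotent, and similarly so is $B'$.

Proposition~\ref{cartan} now applies to $(G',A',B',t,h)$. For $\lambda\neq0$ it gives
\[
h_\lambda\in[t,P]\subset[h,P]+D\subset[h,G]+G^t .
\]
This is \eqref{tangent}, and we conclude by Lemma~\ref{euler}.
\end{proof}

\section{Solvability and identities}

We first combine the two preceding sections to prove Theorem~\ref{A}. We then turn to characteristic $2$, and end with the applications to Lie rings and to post-Lie algebras.

\subsection{Characteristic different from two}

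\begin{proof}[Proof of Theorem~\ref{A}]
Extending scalars, we may assume that $k$ is infinite. We take `small' to mean solvable, and suppose that a critical decomposition exists.

For a grading as in Theorem~\ref{graded}, choose a $k$-linear functional $\theta$ on the span of $\Phi$ which is injective on $\Phi$. Letting $\theta(\chi)$ act on $L\sh_\chi$ defines a diagonalizable $R$-linear derivation with finitely many eigenvalues and with kernel $L\sh_0$. We call it a \emph{degree derivation}.

\smallskip
\emph{The first grading.} Apply Theorem~\ref{graded} with the summands exchanged, and let $h$ be a degree derivation. It annihilates $B\sh$, so we have a decomposition
\[
L\sh\rtimes kh=A\sh+(B\sh\oplus kh).
\]
The nilpotency classes are unchanged. So are the two invariants $j$, because $j(B\sh)\geq2$ and $\gamma_j(B\sh\oplus kh)=\gamma_j(B\sh)$ for $j\geq2$. Changing notation, we may therefore start from a critical decomposition $L=A+B$ in which the center of $B$ contains an element $h$ such that $\ad h$ is diagonalizable, has finitely many eigenvalues, and has solvable kernel $L^h$.

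\smallskip
\emph{The second grading.} Apply Theorem~\ref{graded} to this decomposition. From now on $R$, $\Fm$ and $L\sh$ refer to this second application. Let $t$ be a degree derivation of $L\sh$. It annihilates $A\sh$ and has solvable kernel.

Write $h$ also for $\rho(h)$. This derivation annihilates $B\sh$, and it is diagonalizable since it satisfies the minimal polynomial of $\ad h$. The projection onto its kernel is a polynomial in $h$. Hence the elements of the kernel are represented by sequences in $CL^h$, and the kernel is solvable.

\smallskip
\emph{The toral datum.} The Lie algebra $\Der_R(L\sh)$ is torsion-free, and
\[
G_{\rm in}=\{\delta\in\Der_R(L\sh):\ \Fm\delta\subset\ad L\sh\}
\]
is an ideal in it. By \eqref{inner} it contains $h$. Put $G=G_{\rm in}+Rt$. The operators $\ad t$ and $\ad h$ are diagonalizable, with finitely many eigenvalues, on $\End_R(L\sh)$ and hence on $G$. Therefore
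\[
(G,\ \ad A\sh+Rt,\ \ad B\sh+Rh,\ t,\ h)
\]
is a toral datum. Let $I$ be the ideal occurring in Theorem~\ref{pair}.

Put $Q=\ad L\sh$ and $K=Q\cap I$; both are ideals of $G$. The centralizers $Q^t$ and $Q^h$ are the images of the kernels of $t$ and $h$ in $L\sh$, so they are solvable. Since $h\in I$, we have $[h,Q]\subset K$. Thus $Q/K$ is a quotient of $Q^h$, and is solvable.

By Theorem~\ref{pair}, the subalgebra $W$ generated by $[t,K]$ is nilpotent. As $K=(K\cap Q^t)\oplus[t,K]$, this subalgebra is an ideal of $K$, and $K/W$ is a quotient of $K\cap Q^t$. So $K$ is solvable. It follows that $Q$ is solvable, and hence so is $L\sh$. This contradicts Theorem~\ref{graded}.
\end{proof}

\subsection{Characteristic two}

\begin{remark}
The restriction in Theorem~\ref{A} is necessary, as Petravchuk~\cite{Pet} showed. For the reader's convenience we describe an example of this kind. In characteristic $2$ the symmetric $3\times3$ matrices form a Lie algebra. It is not solvable, since the matrices with zero diagonal form a nonzero perfect subalgebra. It is the sum of the abelian subalgebra of diagonal matrices and the subalgebra of matrices with zero row sums. The latter is a Heisenberg algebra: with $u=(1,1,0)^T$ and $v=(0,1,1)^T$, it is spanned by $uu^T$, $vv^T$ and their commutator $uv^T+vu^T$, which commutes with both.
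\end{remark}

We use the following theorem of Bahturin and Zaicev~\cite{BZ}: \emph{if a Lie algebra over a field is graded by a finite group, and its identity component satisfies a nontrivial polynomial identity, then so does the whole algebra.}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{A} we may assume that $k$ has characteristic $2$. Let $\mathcal F$ be the family of all nonzero multilinear Lie polynomials. By linearization, `small' then means satisfying a nontrivial identity.

If the theorem were false, there would be a critical decomposition. Theorem~\ref{graded} would then give an algebra $L\sh$ which is not small, but is graded by the additive group generated by $\Phi$, with $L\sh_0$ small. This group is finite, since $\Phi$ is a finite subset of a vector space in characteristic $2$. This contradicts the theorem just quoted.
\end{proof}

\subsection{Applications}

\subsubsection{Uniform bounds for Lie rings}

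\begin{proof}[Proof of Theorem~\ref{B}]
It suffices to show that each Lie ring $L$ which is a sum of two nilpotent subrings satisfies $2^eL^{(d)}=0$ for some $d$ and $e$. Indeed, if there were no uniform choice for a given $c$, we could find such rings $L_i$, with summands of class at most $c$ and $2^iL_i^{(i)}\neq0$. Their direct sum would contradict this statement.

By Theorem~\ref{A}, the $\Qb$-algebra $L^{\Nb}\ot\Qb$ is solvable, say of derived length at most $d_1$. We claim that $nL^{(d_1)}=0$ for some integer $n\geq1$. Otherwise, for each $i$, the multilinear polynomial defining $L^{(d_1)}$ has a value in $L$ which is not annihilated by $i!$. Together these form a value in $L^{\Nb}$ of infinite additive order, which is impossible.

Write $n=2^em$ with $m$ odd. For each prime $p$ dividing $m$, Theorem~\ref{A} applied to $L/pL$ gives $L^{(d_p)}\subset pL$ for some $d_p$. Hence $(m'L)^{(d_p)}\subset pm'L$ for every integer $m'$. Running through the prime factors of $m$, with multiplicity, we obtain $L^{(d_2)}\subset mL$ for some $d_2$. Then
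\[
2^eL^{(d_1+d_2)}\subset2^e(mL)^{(d_1)}\subset nL^{(d_1)}=0 .\qedhere
\]
\end{proof}

\subsubsection{Post-Lie algebras}

Let $\Fg=(V,[\,,])$ and $\Fn=(V,\{\,,\})$ be two Lie algebra structures on a vector space $V$. A \emph{post-Lie structure} on $(\Fg,\Fn)$ is an action $(x,y)\mapsto x\cdot y$ of $\Fg$ on $\Fn$ by derivations, such that
\[
[x,y]=\{x,y\}+x\cdot y-y\cdot x .
\]
In finite dimension and characteristic $0$, the nilpotency of $\Fg$ is known to imply the solvability of $\Fn$. This fact motivated the question about derived length in~\cite{Burde}. The reduction to a sum of two nilpotent subalgebras mentioned there now gives the following.

\begin{corollary}
Let $(\Fg,\Fn)$ be a pair of any dimension, over a field of characteristic different from $2$, which admits a post-Lie structure. If $\Fg$ is nilpotent of class at most $c$, then $\Fn$ is solvable, of derived length at most $d(c)$.
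\end{corollary}

\begin{proof}
The defining identity says that the diagonal of $\Fn\rtimes\Fg$ is a subalgebra isomorphic to $\Fg$. The semidirect product is the sum of this subalgebra and $0\oplus\Fg$, so Theorem~\ref{B} applies.
\end{proof}

\end{document}
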